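\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ddt}{\frac{\ud}{\ud t}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Global stability of the two-dimensional Kolmogorov flow\\ up to the critical Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
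We consider the Kolmogorov flow $(R\sin y,0)$ on long tori and on the infinite strip, where long waves become linearly unstable at $R_{\rm crit}=\sqrt2$. We prove that for $R\le R_{\rm crit}$ the flow is stable against finite-energy perturbations of arbitrary size, whatever the length of the domain. Thus $R_{\rm crit}$ is the exact threshold for global stability uniformly in the length, although the threshold of the energy method tends to zero as the length grows. We also find the exact decay rates of large localized perturbations on the strip. They are $t^{-1/4}$ for $R<R_{\rm crit}$ and $t^{-1/8}$ for $R=R_{\rm crit}$.
\end{abstract}

\section{Introduction}
In his seminar of 1958--1959, Kolmogorov suggested a viscous fluid driven by a sinusoidal force as a model for the onset of turbulence \cite{AM60}. In dimensionless form the model is
\begin{equation}\label{NS}
\rd_t u+u\cdot\nabla u+\nabla p=\Delta u+(R\sin y,0),\qquad \nabla\cdot u=0,\qquad (x,y)\in\Omega=\X\times\T .
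\end{equation}
Here $R>0$ is the Reynolds number, $\T=\R/2\pi\mathbb{Z}$, and $\X$ is either $\T_\alpha=\R/\frac{2\pi}{\alpha}\mathbb{Z}$ or $\R$. The laminar solution $U=(R\sin y,0)$ is called the Kolmogorov flow.

Its linear theory goes back to Meshalkin and Sinai \cite{MS61} and Yudovich \cite{Y65}. For $\alpha<1$, stability is lost at a value $R_L(\alpha)$, which tends to
\[
R_{\rm crit}=\sqrt2
\]
as $\alpha\to0$; see \cite{CDMV25} for general periodic profiles. Near $R_{\rm crit}$, Nepomnyashchii \cite{N76} and Sivashinsky \cite{S85} formally derived a Cahn--Hilliard equation for small long waves. The bifurcating branches were computed by Okamoto and Sh\=oji \cite{OS93}, and Matsuda and Miyatake \cite{MM02} proved that they are supercritical for $\alpha$ close to $1$. None of these results excludes other long-time behavior of large amplitude below the linear threshold.

Whether $U$ attracts \emph{all} solutions is the problem of global stability. For $\alpha\ge1$ the answer is positive at every $R$, by Yudovich \cite{Y65} and Marchioro \cite{M86}. The proof uses the difference of enstrophy and energy, which is no longer nonnegative when $\alpha<1$. For long domains one is left with the energy method, applied to this flow by Fukuta and Murakami \cite{FM95}. It requires $R=O(\alpha)$, and on the strip it gives nothing (Remark~\ref{RMKE}). In the presence of drag, the energy--enstrophy method of Tsang and Young \cite{TY08} narrows the gap to the linear threshold but does not close it. Such gaps are typical of shear flows. For plane Couette and Poiseuille flows in two dimensions, quartic Lyapunov functionals have recently given moderate improvements of the energy threshold \cite{FGC22,IAF26,DCG26}. As far as we know, global stability of the Kolmogorov flow on long domains up to $R_{\rm crit}$ has remained open.

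The purpose of this paper is to settle this question, including the value $R=R_{\rm crit}$. From now on $0<\alpha\le1$. The perturbation $v=u-U$ solves
\begin{equation}\label{PERT}
\rd_t v+U\cdot\nabla v+v\cdot\nabla U+v\cdot\nabla v+\nabla p=\Delta v,\qquad\nabla\cdot v=0,\qquad v(0)=v_0 .
\end{equation}
We take $v_0$ in the space $\cH$ of divergence-free fields in $L^2(\Omega)$, with zero mean when $\X=\T_\alpha$.

\begin{definition}
The flow $U$ is \emph{nonlinearly stable} if $\sup_{t\ge0}\|v(t)\|_{L^2}\to0$ as $\|v_0\|_{L^2}\to0$, and \emph{nonlinearly unstable} otherwise. It is \emph{globally stable} if it is nonlinearly stable and $\|v(t)\|_{L^\infty}\to0$ as $t\to\infty$ for every $v_0\in\cH$.
\end{definition}

Our contributions are the following.
\begin{itemize}
\item {\bf The threshold of global stability.} The flow is globally stable on the strip if and only if $R\le R_{\rm crit}$. The same condition is necessary and sufficient for global stability on all tori at once.
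\item {\bf Absence of subcritical states.} For $R\le R_{\rm crit}$, on every torus, $U$ is the only steady or recurrent solution with zero mean. The energy of a perturbation never grows by more than a factor of $3$.
\item {\bf Exact rates for large data.} Localized perturbations on the strip decay at the rate of the one-dimensional heat equation if $R<R_{\rm crit}$, and at half that rate if $R=R_{\rm crit}$.
\end{itemize}

We write $\av{\cdot}$ for the average in $y$, and $\int$ for the integral over $\X$ in $x$. The norm $\|\cdot\|$ and the inner product $(\cdot,\cdot)_{L^2}$ are those of $L^2(\Omega,\ud x\,\ud y/2\pi)$. For functions of $x$ alone, $\|\cdot\|$ is therefore the norm of $L^2(\X)$. We set $\nabla^\perp=(-\rd_y,\rd_x)$. The symbol $\lesssim$ hides an absolute constant.

The first theorem is the main result.

\begin{theorem}\label{thm1}
Let $0<R\le\sqrt2$, and let $\X=\R$ or $\X=\T_\alpha$. For every $v_0\in\cH$, the solution of \eqref{PERT} satisfies
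\[
\sup_{t\ge0}\|v(t)\|^2\le3\|v_0\|^2,\qquad\lim_{t\to\infty}\|v(t)\|_{L^\infty}=0 .
\]
If $\X=\T_\alpha$, then with an absolute constant $c_0>0$,
\begin{equation}\label{EXP}
\|v(t)\|^2\le6\,e^{-c_0\alpha^2(2-R^2+\alpha^2)t}\,\|v_0\|^2\qquad\mbox{for all }t\ge0 .
\end{equation}
\end{theorem}

\begin{remark}\label{RMKE}
The energy method relies on the right-hand side of
\begin{equation}\label{RO}
\frac12\ddt\|v\|^2=-\|\nabla v\|^2-R\int\av{v_1v_2\cos y}
\end{equation}
being nonpositive. For $v=\nabla^\perp(\alpha^{-1}\sin\alpha x+\sqrt2\,s\cos\alpha x\sin y)$, it equals
\[
\Big(\frac{Rs}{\sqrt2}-\alpha^2-s^2(1+\alpha^2)^2\Big)\|\cos\alpha x\|^2 .
\]
Taking $s=\alpha/(1+\alpha^2)$, we see that the method fails as soon as $R>2\sqrt2\,\alpha(1+\alpha^2)$.
\end{remark}

The second theorem gives the rates on the strip. Again there is no smallness assumption.

\begin{theorem}\label{thm2}
Let $\X=\R$ and $v_0\in\cH$. Assume that $V_0=\av{(v_0)_2}$ satisfies $(1+|x|)V_0\in L^1(\R)$. Then there is $C=C(R,v_0)$ such that for all $t\ge1$,
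\[
\|v(t)\|\le Ct^{-\frac14}\quad\mbox{if }0<R<\sqrt2,\qquad\qquad\|v(t)\|\le Ct^{-\frac18}\quad\mbox{if }R=\sqrt2 .
\]
If $\int V_0\ne0$, the reverse inequalities hold for large $t$ with another positive constant.
\end{theorem}

The last statement follows by a standard argument from the known linear instability. We include it to show that the range in Theorem~\ref{thm1} is optimal.

\begin{theorem}\label{thm3}
Let $R>\sqrt2$. There is $\alpha_R>0$ such that $U$ is nonlinearly unstable if $\X=\R$, or if $\X=\T_\alpha$ with $\alpha<\alpha_R$. More precisely, there are $\eta_0,C>0$ such that for each $\eta\in(0,\eta_0)$, some $v_0\in\cH$ with $\|v_0\|\le\eta$ satisfies $\|v(T_\eta)\|\ge\eta_0$ at a time $T_\eta\le C\ln\frac1\eta$.
\end{theorem}

Let us outline the proofs. The form of our results is modeled on the work of Ahn, Kim and Kim \cite{AKK26} on constant states of the Keller--Segel system, whose linearization is
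\begin{equation}\label{KS}
\rd_tn=\Delta(n-\mathsf{A}c),\qquad\rd_tc=\Delta c-c+n .
\end{equation}
At the threshold $\mathsf A=1$ they estimate $\|n\|^2+\|\nabla c\|^2$. The coupling then uses up the first-order dissipation exactly, and what remains is $\|\Delta c\|^2$, which leads to half the heat rates. In Section~\ref{SEC2} we split $u$ into a mean transverse velocity $V(x)$, a first harmonic in $y$ with complex amplitude $a(x)$, and higher harmonics. For long waves, $(V,a)$ obeys \eqref{KS} with $\mathsf A=R^2/2$. The analogous functional is $\|V\|^2+\|a_x\|^2$.

The argument of \cite{AKK26} is for small data. To treat large data, we add the energy of the higher harmonics and the squared distance from $a$ to the disc of radius $R/\sqrt2$. In Section~\ref{SEC3} we show that the resulting non-quadratic functional decreases along every solution. The computation resembles the background method \cite{DC92}, but here the background flow is obtained from the solution by a projection. In Section~\ref{SEC4} we combine the dissipation with an $\dot H^{-1}$ estimate, in the spirit of Otto and Westdickenberg \cite{OW14}. Section~\ref{SEC5} treats the supercritical case.

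\section{Preliminary}\label{SEC2}
The following facts are classical; see, e.g., \cite{CF88}. The usual proof also applies on the strip, where the Leray projection is a Fourier multiplier and $\|f\|_{L^4}^2\le C\|f\|\|f\|_{H^1}$.

\begin{lemma}\label{LWP}
For $R>0$ and $v_0\in\cH$, problem \eqref{PERT} has a unique solution $v\in\mathcal C([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);H^1)$. It belongs to $\mathcal C^1((0,\infty);H^k)$ for every $k$. If $\sup_{t\geq 0}\|v(t)\|<\infty$, then $v$ and $\rd_tv$ are bounded in every $H^k$ for $t\ge1$.
\end{lemma}

Set
\[
r=R/\sqrt2,\qquad K=(1-\rd_x^2)^{-1}.
\]
For a complex function $f(x)$, write $[f]=\sqrt2\re(fe^{iy})$ and $[f]_2=\sqrt2\re(fe^{2iy})$. Then $\rd_y[f]=[if]$, and
\begin{equation}\label{PROD}
\av{[f][g]}=\re(f\bar g),\qquad\av{[f][g][k]_2}=\tfrac1{\sqrt2}\re(fg\bar k).
\end{equation}
For a real function $g(x,y)$, let $\{g\}=\sqrt2\av{ge^{-iy}}$, so that $\{[f]\}=f$.

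By incompressibility $\av{v_1}$ does not depend on $x$, so it vanishes for $v\in\cH$. Hence
\[
u=(0,V)+A+h,\qquad A=\nabla^\perp[a]=([-ia],[a_x]).
\]
Here $V(x,t)$ is real, $a(x,t)$ is complex, and the divergence-free field $h$ contains only the modes $e^{iny}$ with $|n|\ge2$. We denote the second harmonic of $h$ by $\nabla^\perp[\zeta]_2$. The laminar flow is $U=\nabla^\perp[r]$, and therefore
\begin{equation}\label{NORM}
\av{|v|^2}=V^2+|a-r|^2+|a_x|^2+\av{|h|^2}.
\end{equation}
Since $\rd_xh_1=-\rd_yh_2$, we also have
\begin{equation}\label{POIN}
\|\nabla h\|^2\ge\|\rd_yh_1\|^2+2\|\rd_yh_2\|^2\ge4\|h_1\|^2+8\|h_2\|^2 .
\end{equation}
The equations for $V$ and $a$ are derived in Appendix~\ref{secA1}.

\begin{lemma}\label{MODES}
Let $\tilde u=A+h$, $n_1=\{\tilde u_1\tilde u_2\}$ and $n_2=\{\tilde u_2^2-\tilde u_1^2\}$. Then $V_t=j_x$ and $a_t=f-z$, where
\[
j=V_x+\im(\bar aa_x)-\av{h_1h_2},\qquad z=(1+iV)a-r,
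\]
\[
f=a_{xx}+n_1+\rd_xK(-2iV_xa+2\rd_xn_1+in_2).
\]
\end{lemma}

\begin{remark}
Linearize at $(V,a,h)=(0,r,0)$ and keep only the first term of $f$. Then $n=V$ and $c=-r^{-1}\im a$ solve \eqref{KS} with $\mathsf A=r^2$. Thus $\mathsf A=1$ corresponds to $R=\sqrt2$. This observation serves only as a comparison.
\end{remark}

\section{Subcritical and Critical Cases: Proof of Theorem~\ref{thm1}}\label{SEC3}
In this section $0<r\le1$ and $t>0$. Define
\[
\rho=(|a|-r)_+,\qquad m=1+\frac\rho r,\qquad b=\frac am,\qquad\beta=Kb,\qquad\gamma=\beta_x .
\]
Thus $b$ is the point nearest to $a$ in the closed disc of radius $r$ about $0$, and $|a-b|=\rho\le|a-r|$. The projection onto the disc is Lipschitz and fixes $r$. Hence $b-r$ and $\rho$ lie in $H^1\cap W^{1,\infty}$, and $\beta-r\in H^3$. This regularity justifies the integrations by parts below. Note that
\begin{equation}\label{BG}
b=\beta-\gamma_x,\qquad b_x=\gamma-\gamma_{xx}.
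\end{equation}
Our Lyapunov functional is
\[
E=\|V\|^2+\|a_x\|^2+\|h\|^2+\|\rho\|^2 .
\]
By \eqref{NORM} and $v_2=V+[a_x]+h_2$, it satisfies
\begin{equation}\label{ECOMP}
\|v_2\|^2\le E\le\|v\|^2 .
\end{equation}

\subsection{A Priori Estimates}
We use the abbreviations
\[
X^2=\|(m\gamma)_x\|^2+\|m\gamma_{xx}\|^2,\qquad Y^2=X^2+\|\rho\|^2+\|a_{xx}\|^2,\qquad W=\gamma a-\beta a_x .
\]
The first lemma does not use the equation.

\begin{lemma}\label{PROJ}
We have
\begin{gather}
|\beta|^2+|\gamma|^2\le r^2,\label{P1}\\
\|\rho_x\|^2\le\|\rho\|\|a_{xx}\|,\label{P2}\\
\|a_x\|^2+\re\int a_x\overline{(a-b)_x}\ge\|m\gamma\|^2+X^2,\label{P3}\\
\|W\|\le X+\tfrac54\|\rho_x\|.\label{P4}
\end{gather}
\end{lemma}

\begin{proof}
The operator $K$ is convolution on $\R$ with $\frac12e^{-|x|}$. Hence $(\beta\pm\gamma)(x)=\int_0^\infty e^{-s}b(x\pm s)\,\ud s$, and so $|\beta\pm\gamma|\le r$. The parallelogram law gives \eqref{P1}.

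On the open set where $|a|>r$ we have $|b|=r$. Almost everywhere outside this set we have $m_x=0$. Therefore $m_x\re(\bar bb_x)=0$ and $|m_xb|=|\rho_x|$ almost everywhere. Since $a_x=m_xb+mb_x$, it follows that
\begin{equation}\label{POLAR}
|a_x|^2=\rho_x^2+m^2|b_x|^2,\qquad\re\big(a_x\overline{(a-b)_x}\big)=\rho_x^2+m(m-1)|b_x|^2\ge\rho_x^2 .
\end{equation}
Integrating the second relation by parts gives \eqref{P2}.

Next, \eqref{BG} and an integration by parts show that
\[
\begin{aligned}
\|mb_x\|^2&=\|m\gamma\|^2+\|m\gamma_{xx}\|^2+2\int\big(m^2|\gamma_x|^2+2mm_x\re(\bar\gamma\gamma_x)\big)\\
&=\|m\gamma\|^2+\|m\gamma_{xx}\|^2+2\|(m\gamma)_x\|^2-2\|m_x\gamma\|^2 .
\end{aligned}
\]
By \eqref{P1}, $|m_x\gamma|\le|\rho_x|$. By \eqref{POLAR}, the left-hand side of \eqref{P3} is at least $\|mb_x\|^2+2\|\rho_x\|^2$. This proves \eqref{P3}.

Finally, $a=mb$ and \eqref{BG} give
\[
W=m(\gamma b-\beta b_x)-m_x\beta b=\beta\,m\gamma_{xx}-\gamma\,(m\gamma)_x+m_x(\gamma^2-\beta b).
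\]
By \eqref{P1} and the Cauchy--Schwarz inequality, the first two terms together have norm at most $rX$. Moreover, $|\gamma^2-\beta b|\le r^2-|\beta|^2+r|\beta|\le\frac54r^2$. Since $m_x=\rho_x/r$ and $r\le1$, we obtain \eqref{P4}.
\end{proof}

The background flow is $B=\nabla^\perp[\beta]$. It satisfies
\begin{equation}\label{DB}
B=([-i\beta],[\gamma]),\qquad\rd_xB=([-i\gamma],[\gamma_x]),\qquad\rd_yB=([\beta],[i\gamma]).
\end{equation}
The interaction of the first two harmonics is controlled by the next lemma, which is proved in Appendix~\ref{secA2}.

\begin{lemma}\label{TRI}
The quantity $\mathcal T=(A\cdot\nabla B,h)_{L^2}+(h\cdot\nabla B,A-B)_{L^2}$ satisfies
\[
|\mathcal T|\le\tfrac1{\sqrt2}\|\nabla h\|\big(\|W\|+\tfrac12\|a_{xx}\|\big).
\]
\end{lemma}

We can now prove the central estimate.

\begin{proposition}\label{LYAP}
Every solution satisfies $\frac12E'+D\le0$ for $t>0$, where
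\[
D=\|m\gamma+iV_xb\|^2+\int(1-|b|^2)V_x^2+\frac1{10}\big(\|\nabla h\|^2+Y^2\big).
\]
All terms of $D$ are nonnegative, because $|b|\le r\le1$.
\end{proposition}

\begin{proof}
The function $a\mapsto\frac12(|a|-r)_+^2$ on $\mathbb C=\R^2$ has the Lipschitz gradient $a-b$. Hence
\[
\tfrac12E'=(\rd_tv,w_0)_{L^2},\qquad w_0=(0,V)+([-i(a-b)],[a_x])+h .
\]
The field $w=u-B=(0,V)+(A-B)+h$ is divergence-free and belongs to $H^1$. By \eqref{BG}, $w_0-w=\nabla[-i\gamma]$. Thus $w_0$ and $w$ have the same inner product with divergence-free fields. Using $\rd_tv=\Delta v-u\cdot\nabla u-\nabla p$ and $(u\cdot\nabla w,w)_{L^2}=0$, we obtain
\begin{equation}\label{EID}
\tfrac12E'=(\Delta v,w_0)_{L^2}-(u\cdot\nabla B,w)_{L^2}.
\end{equation}

\emph{The viscous term.} Since $\Delta v=(0,V_{xx})+\nabla^\perp[a_{xx}-a+r]+\Delta h$,
\[
-(\Delta v,w_0)_{L^2}=\|V_x\|^2+\|\nabla h\|^2+\|a_{xx}\|^2+\|a_x\|^2+\re\int a_x\overline{(a-b)_x}+\re\int(a-r)\overline{(a-b)} .
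\]
The point $r$ lies in the disc, so $\re\big((b-r)\overline{(a-b)}\big)\ge0$. The last integral is therefore at least $\|\rho\|^2$. By \eqref{P3},
\begin{equation}\label{VISC}
-(\Delta v,w_0)_{L^2}\ge\|V_x\|^2+\|m\gamma\|^2+\|\nabla h\|^2+Y^2 .
\end{equation}

\emph{The convective term.} As $B$ contains only the modes $n=\pm1$, it couples only neighboring modes of $u$ and $w$. Thus
\begin{equation}\label{CONV}
(u\cdot\nabla B,w)_{L^2}=\int V\av{\rd_yB\cdot(A-B)}+\int V\av{A\cdot\nabla B_2}+\mathcal T+(h\cdot\nabla B,h)_{L^2}.
\end{equation}
We have $\av{\rd_yB\cdot B}=0$, $\beta=b+\gamma_x$ and $\im(a\bar b)=0$. Hence, by \eqref{PROD} and \eqref{DB},
\[
\av{\rd_yB\cdot(A-B)}=\im(a\bar\beta+a_x\bar\gamma)=\rd_x\im(a\bar\gamma),\qquad
\av{A\cdot\nabla B_2}=\rd_x\av{A_1B_2}=\rd_x\im(a\bar\gamma).
\]
So the first two terms of \eqref{CONV} add up to $-2\int V_x\im(a\bar\gamma)$.

For the third term, \eqref{P2}, \eqref{P4} and the Cauchy--Schwarz inequality give
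\[
\|W\|+\tfrac12\|a_{xx}\|\le X+\tfrac58\|\rho\|+\tfrac98\|a_{xx}\|\le\tfrac{\sqrt{170}}8\,Y .
\]
Since $\sqrt{85}/8<6/5$, Lemma~\ref{TRI} yields
\[
|\mathcal T|\le\tfrac65\|\nabla h\|Y\le\tfrac25\|\nabla h\|^2+\tfrac9{10}Y^2 .
\]

For the last term, \eqref{DB} and \eqref{BG} give $(h\cdot\nabla B)\cdot h=[-i\gamma](h_1^2-h_2^2)+[2\beta-b]h_1h_2$. We use \eqref{P1}, the identity $(h_1^2-h_2^2)^2+(2h_1h_2)^2=|h|^4$, and $|h_1h_2|\le\frac14h_1^2+h_2^2$ to get
\[
|(h\cdot\nabla B)\cdot h|\le\sqrt2\,\big(|h|^2+|h_1h_2|\big)\le2h_1^2+4h_2^2 .
\]
By \eqref{POIN}, it follows that $|(h\cdot\nabla B,h)_{L^2}|\le\frac12\|\nabla h\|^2$.

Inserting these estimates and \eqref{VISC} into \eqref{EID}, we find
\[
\tfrac12E'+\int\big(V_x^2-2V_x\im(a\bar\gamma)+|m\gamma|^2\big)+\tfrac1{10}\big(\|\nabla h\|^2+Y^2\big)\le0 .
\]
Since $a=mb$, the integrand equals $|m\gamma+iV_xb|^2+(1-|b|^2)V_x^2$.
\end{proof}

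We next record what $D$ controls.

\begin{lemma}\label{COER}
We have
\begin{equation}\label{C1}
\|a_x+iV_xb\|^2\lesssim D,\qquad(1-r^2)\|\rd_xv\|^2\lesssim D,\qquad\|\rd_xv\|^2\lesssim D+\|v\|D^{\frac12}.
\end{equation}
If $\X=\T_\alpha$, then also $\alpha^2(2-R^2+\alpha^2)E\lesssim D$.
\end{lemma}

\begin{proof}
By \eqref{BG}, $a_x-m\gamma=m_xb-m\gamma_{xx}$. Together with \eqref{P2}, this gives the first estimate. That estimate implies $\|a_x\|^2\lesssim\|V_x\|^2+D$. Since $\|V_x\|^2\le\|V_xb\|^2+D$, it also implies $\|V_x\|^2\lesssim\|a_x\|^2+D$. Consequently,
\[
\|\rd_xv\|^2=\|V_x\|^2+\|a_x\|^2+\|a_{xx}\|^2+\|\rd_xh\|^2\lesssim D+\min\big(\|V_x\|^2,\|a_x\|^2\big).
\]
The rest of \eqref{C1} follows from $(1-r^2)\|V_x\|^2\le D$ and $\|a_x\|^2\le\|a-r\|\|a_{xx}\|$.

On $\T_\alpha$ we have $\alpha\|a_x\|\le\|a_{xx}\|$, and hence $(1-r^2+\alpha^2)\|\rd_xv\|^2\lesssim D$. Since $V$ has zero mean, $\alpha^2E\lesssim\|\rd_xv\|^2+D$. These two bounds give the last claim.
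\end{proof}

\subsection{Main Proofs}
\subsubsection{Uniform Bound.}
The function $E$ is continuous at $t=0$. By Proposition~\ref{LYAP} and \eqref{ECOMP},
\begin{equation}\label{EINT}
E(t)+2\int_0^tD\,\ud s\le\|v_0\|^2 .
\end{equation}
Since $\av{v_1}=0$, we have $\|\nabla v\|\ge\|v_1\|$. Also $R\|v_1\|\|v_2\|\le\frac12\|v_1\|^2+\|v_2\|^2$. Thus \eqref{RO} gives
\begin{equation}\label{SLAVE}
\ddt\|v\|^2+\|v\|^2\le3\|v_2\|^2\le3E .
\end{equation}
With \eqref{EINT}, this proves $\|v(t)\|^2\le3\|v_0\|^2$. In particular, the $H^k$ bounds of Lemma~\ref{LWP} hold.

\subsubsection{Convergence on the Torus.}
Let $\lambda=c_0\alpha^2(2-R^2+\alpha^2)$. For a small absolute constant $c_0$, we have $\lambda\le\frac12$, and Lemma~\ref{COER} gives $E'+\lambda E\le0$. Inserting $E(t)\le e^{-\lambda t}\|v_0\|^2$ into \eqref{SLAVE} proves \eqref{EXP}. Interpolation with the $H^2$ bound gives convergence in $L^\infty$.

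\subsubsection{Convergence on the Strip.}
By \eqref{C1} and \eqref{EINT}, $\int_t^{t+1}\|\rd_xv\|^2\,\ud s\to0$ as $t\to\infty$. Since $\rd_tv$ is bounded in $H^1$, it follows that $\|\rd_xv(t)\|\to0$. Hence
\begin{equation}\label{MU}
\mu^2:=\sup_{x\in\R}\av{|v|^2}\le2\|v\|\|\rd_xv\|\longrightarrow0 .
\end{equation}
As $\nabla v$ is uniformly bounded for $t\ge1$, we conclude that $\|v(t)\|_{L^\infty}\to0$. \qed

\section{Temporal Decay Rates: Proof of Theorem~\ref{thm2}}\label{SEC4}
In this section $\X=\R$, $0<r\le1$ and $t\ge1$. Constants $C$ may depend on $R$ and $v_0$. By Theorem~\ref{thm1} and Lemma~\ref{LWP}, the functions $V$, $a$, $h$ and their spatial derivatives are uniformly bounded. We write $O(s)$ for a function whose $L^2(\R)$ norm is at most $Cs$. The quantity $\mu$ is defined in \eqref{MU}.

\subsection{A Priori Estimates}
We first estimate the terms in Lemma~\ref{MODES}.

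\begin{lemma}\label{FJ}
The functions $q:=a_x+iV_xa$, $j$ and $f$ are $O(D^{1/2})$. Moreover,
\[
f=3a_{xx}+\rd_xO(D^{1/2})+O(\mu D^{1/2}).
\]
\end{lemma}

\begin{proof}
The bound for $q$ follows from \eqref{C1} and $|a-b|=\rho$. For $j$, write
\[
j=(1-|b|^2)V_x-(|a|^2-|b|^2)V_x+\im(\bar aq)-\av{h_1h_2},
\]
and use $0\le1-|b|^2\le1$ and $0\le|a|^2-|b|^2\le C\rho$.

A product of two first harmonics has no first harmonic. Hence every term of $n_1$ and $n_2$ contains a factor $h$, and $n_1,n_2=O(D^{1/2})$. More precisely, by \eqref{NORM},
\[
n_1=\{A_1h_2+h_1A_2+h_1h_2\}=\{U_1h_2\}+O(\mu\|h\|)=\tfrac{iR}2\zeta_x+O(\mu\|h\|),
\]
where $\|\zeta\|\le\|h\|$. Using $-iV_xa=a_x-q$ and $K=1+K\rd_x^2$, we rewrite $f$ as
\[
f=3a_{xx}+n_1+\rd_xK\big(2\rd_xa_{xx}-2q+2\rd_xn_1+in_2\big).
\]
Both claims about $f$ follow, because $K$, $\rd_xK$ and $\rd_x^2K$ are bounded on $L^2$.
\end{proof}

The next lemma shows that $a$ stays close to $r/(1+iV)$.

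\begin{lemma}\label{FULL}
Let $d=(D+\|z\|^2)^{1/2}$. There is $\varepsilon>0$ such that $\cE=E+\varepsilon\|z\|^2$ satisfies
\[
C^{-1}\|v\|^2\le\cE\le C\|v\|^2,\qquad\cE'+\varepsilon d^2\le0,\qquad\|v\|^2\le C(\|V\|^2+d^2).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{MODES}, $z_t=(1+iV)(f-z)+ij_xa$. Hence
\[
\frac12\ddt\|z\|^2+\|z\|^2=\re\int(1+iV)f\bar z+\int j\,\rd_x\im(a\bar z).
\]
We have $z_x=q+iVa_x$ and $\re(a\bar a_x)=\re(a\bar q)$. Therefore
\[
\rd_x\im(a\bar z)=\im(a_x\bar z)+\im(a\bar q)-V\re(a\bar q)=O(\|z\|+D^{1/2}).
\]
Lemma~\ref{FJ} and Young's inequality give $\ddt\|z\|^2+\|z\|^2\le CD$. With Proposition~\ref{LYAP}, this proves the differential inequality for small $\varepsilon$. The other claims follow from \eqref{NORM}, $a-r=z-iVa$ and $\|a_x\|^2\le\|a-r\|\|a_{xx}\|$.
\end{proof}

We now put the equation for $V$ in Cahn--Hilliard form, with controlled errors. Let
\[
F(V)=\int_0^V\Big(1-\frac{r^2}{(1+s^2)^2}\Big)\ud s .
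\]
Then $VF(V)\ge(1-r^2)V^2$ and $|F(V)|\le|V|$. If $r=1$, then also $|F(V)|\le|V|^3$.

\begin{lemma}\label{CH}
We have $j+r\im a_{xt}=\rd_x(F(V)+J)+g$, where
\[
\|g\|_{L^1}\le Cd\|\rd_xv\|,\qquad J=O(d),\qquad J=\rd_x\big(-3rV_x\re a+O(d)\big)+O(\mu d).
\]
\end{lemma}

\begin{proof}
Write $a=a^*+z^*$, where $a^*=r/(1+iV)$ and $z^*=z/(1+iV)$. Then
\[
\im(\bar aa_x)=\im(\overline{a^*}a^*_x)+\rd_x\im(\overline{a^*}z^*)+\im\big(\overline{z^*}(a^*_x+a_x)\big),
\]
and
\[
\im(\overline{a^*}a^*_x)=-\frac{r^2V_x}{(1+V^2)^2},\qquad\overline{a^*}z^*=\frac{rz}{1+V^2}.
\]
Since $z=f-a_t$, the stated identity holds with
\[
J=r\im f-\frac{rV^2}{1+V^2}\im z,\qquad g=\im\big(\overline{z^*}(a^*_x+a_x)\big)-\av{h_1h_2}.
\]
The bound for $g$ follows from $|a_x^*|\le|V_x|$ and $\|h_2\|\le\|\rd_yh_2\|=\|\rd_xh_1\|$. The claims about $J$ follow from Lemma~\ref{FJ}, $|V|\le\mu$ and $\im a_x=-V_x\re a+\im q$.
\end{proof}

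\subsection{Main Proofs}
Let $\ell=t^\kappa$, where $\kappa=\frac12$ if $r<1$ and $\kappa=\frac14$ if $r=1$. The upper bounds of Theorem~\ref{thm2} amount to $\cE\le C\ell^{-1}$.

Let $M=\int V_0$. Fix a smooth function $\Gamma$ equal to $0$ on $(-\infty,-1]$ and to $M$ on $[1,\infty)$. Then $G(x,t)=\rd_x\big(\Gamma(x/\ell)\big)$ satisfies
\[
\|G\|^2\le C\ell^{-1},\qquad\|G_x\|^2+\|G\|_{L^4}^4\le C\ell^{-3},\qquad\|xG\|^2\le C\ell .
\]
Define
\[
\phi(x,t)=\int_{-\infty}^xV_0\,\ud x'-\Gamma(x/\ell)+\int_0^tj(x,s)\,\ud s+r\im a_x(x,t).
\]
The first two terms together lie in $L^1\cap L^\infty$, by the assumption on $V_0$. Also $j=V_x-\av{u_1u_2}$ lies in $L^1_{\rm loc}([0,\infty);L^2)$, by Lemma~\ref{LWP}. Thus $\phi\in\mathcal C^1([1,\infty);L^2)$, and Lemmas~\ref{MODES} and \ref{CH} give
\begin{equation}\label{PHI}
\phi_x=V-G+r\im a_{xx},\qquad\phi_t=\rd_x(F(V)+J)+g+\frac\kappa t\,xG .
\end{equation}
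Below $t\ge t_0$, where $t_0$ is large. In particular, by \eqref{MU}, we may assume that $\re a\ge r/2$.

\subsubsection{Reduction to a Bound for $\phi$.}
Multiply the first equation of \eqref{PHI} by $V$ and integrate by parts. With Lemma~\ref{FULL} we obtain
\[
\cE\le C\big(\|\phi\|\|\rd_xv\|+\ell^{-1}+d^2\big).
\]
By \eqref{C1}, $\|\rd_xv\|\le Cd$ if $r<1$, and $\|\rd_xv\|\le C(d+\cE^{1/4}d^{1/2})$ if $r=1$. In both cases $\|\phi\|d\le(\ell^{-2}\|\phi\|^2)^{1/2}(td^2)^{1/2}$. If $r=1$, then also
\[
\|\phi\|\cE^{\frac14}d^{\frac12}=(\ell^{-2}\|\phi\|^2)^{\frac12}\,\cE^{\frac14}\,(td^2)^{\frac14}.
\]
For large $t_0$, Young's inequality therefore gives $\cE\le\varepsilon td^2+C(\ell^{-2}\|\phi\|^2+\ell^{-1})$. By Lemma~\ref{FULL},
\begin{equation}\label{ODI}
(t\cE)'\le C\big(\ell^{-2}\|\phi\|^2+\ell^{-1}\big).
\end{equation}
Hence the upper bounds follow once we prove
\begin{equation}\label{GOAL}
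\|\phi(t)\|^2\le C\ell .
\end{equation}

Set $I=-\int(V-G+r\im a_{xx})(F(V)+J)$. Since $\phi_x$ is bounded in $L^2$, we have $\|\phi\|_{L^\infty}\le C\|\phi\|^{1/2}$. Then \eqref{PHI} and Lemma~\ref{CH} give
\[
\frac12\ddt\|\phi\|^2\le I+C\|\phi\|^{\frac12}d\|\rd_xv\|+Ct^{-1}\ell^{\frac12}\|\phi\| .
\]
We integrate, take the supremum over $[t_0,t]$, and apply Young's inequality. This yields
\begin{equation}\label{PHIEST}
\|\phi(t)\|^2\le C\ell+C\int_{t_0}^tI_+\,\ud s+C\Big(\int_{t_0}^td\|\rd_xv\|\,\ud s\Big)^{\frac43}.
\end{equation}

\subsubsection{Upper Bound for $R<\sqrt2$.}
Here $VF(V)\ge(1-r^2)V^2$ with $r<1$, and $J$ and $a_{xx}$ are $O(d)$. Young's inequality gives $I\le C(\|G\|^2+d^2)\le C(t^{-1/2}+d^2)$. Moreover, $d\|\rd_xv\|\le Cd^2$, and $d^2$ is integrable in time by Lemma~\ref{FULL}. So \eqref{PHIEST} implies \eqref{GOAL}.

\subsubsection{Upper Bound for $R=\sqrt2$.}
Let $N=\|v\|+\|G\|$. We estimate $I$ in three parts. First, $-(V-G)F(V)\le0$ where $|V|\ge|G|$, and $-(V-G)F(V)\le GF(V)\le G^4$ elsewhere. Second, by Lemma~\ref{CH} and $\re a\ge\frac12$,
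\[
-\int(V-G)J\le\int(V_x-G_x)\big(-3V_x\re a+O(d)\big)+CN\mu d\le C\big(\|G_x\|^2+d^2+N\mu d\big).
\]
Third, $|\int(F(V)+J)\im a_{xx}|\le Cd(\mu^2\|v\|+d)$. Altogether,
\begin{equation}\label{ICRIT}
I\le C\big(t^{-\frac34}+d^2+N\mu d\big).
\end{equation}

Suppose that $\|v(t)\|\le Ct^{-\sigma}$ for some $\sigma\in[0,\frac18)$. Then $N\le Ct^{-\sigma}$ as well. For $T\ge t_0$, Lemma~\ref{FULL}, \eqref{C1} and \eqref{MU} give in turn
\[
\int_T^{2T}d^2\,\ud t\le CT^{-2\sigma},\qquad\int_T^{2T}\|\rd_xv\|^2\,\ud t\le CT^{\frac12-2\sigma},\qquad\int_T^{2T}\mu^2\,\ud t\le CT^{\frac34-2\sigma}.
\]
Using the Cauchy--Schwarz inequality and summing over dyadic intervals, we get
\[
\int_{t_0}^tN\mu d\,\ud s\le Ct^{\frac38-3\sigma},\qquad\int_{t_0}^td\|\rd_xv\|\,\ud s\le Ct^{\frac14-2\sigma}.
\]
Since $\frac43(\frac14-2\sigma)\le\frac38-3\sigma$, it follows from \eqref{PHIEST} and \eqref{ICRIT} that
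\begin{equation}\label{ITER}
\|\phi(t)\|^2\le C\big(t^{\frac14}+t^{\frac38-3\sigma}\big).
\end{equation}
Theorem~\ref{thm1} allows us to take $\sigma=0$. Then \eqref{ITER} and \eqref{ODI} give $\cE\le Ct^{-1/8}$. We may therefore take $\sigma=\frac1{16}$, and now \eqref{ITER} gives \eqref{GOAL}.

\subsubsection{Lower Bounds.}
Let $\chi\in\mathcal C_c^\infty(\R)$ equal $1$ on $[-1,1]$. For $\Lambda\ge1$, put $\chi_\Lambda(x)=\chi(x/(\Lambda\ell))$. By \eqref{PHI} and \eqref{GOAL},
\[
|M|=\Big|\int G\chi_\Lambda\Big|=\Big|\int V\chi_\Lambda+\int(\phi-r\im a_x)\rd_x\chi_\Lambda\Big|\le C(\Lambda\ell)^{\frac12}\|V\|+C\Lambda^{-\frac12},
\]
where $C$ does not depend on $\Lambda$. If $M\neq0$, a large fixed $\Lambda$ gives $\|v\|\ge\|V\|\ge C^{-1}\ell^{-1/2}$. \qed

\section{Supercritical Case: Proof of Theorem~\ref{thm3}}\label{SEC5}
We use the following known result \cite{MS61,Y65}; see also \cite[Theorem~1.1]{CDMV25}. If $R>\sqrt2$, there is $\alpha_R>0$ such that for each $k\in(0,\alpha_R)$, the linearization of \eqref{PERT} has a nonzero solution $e^{\lambda t}\nabla^\perp(e^{ikx}\psi(y))$ with $\re\lambda>0$ and $\psi\in\mathcal C^\infty(\T)$. The passage to nonlinear instability follows Henry \cite[Section~5.1]{H81}.

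\subsection{A Priori Estimates}
Let $S$ be the time-one map of the linearized equation on the complexification of $\cH$, and let $\varrho$ be its spectral radius.

\begin{lemma}\label{TIMEONE}
In the setting of Theorem~\ref{thm3}, we have $\varrho>1$, and $\|v(1)-Sv_0\|\le C\|v_0\|^2$ for all $v_0\in\cH$.
\end{lemma}

\begin{proof}
On the torus we take $k=\alpha$, so that $\lambda$ is an eigenvalue of the generator. On the strip we multiply the stream function and the pressure of the growing mode by a cutoff $\chi(x/L)$. The resulting error in the equation has relative size at most $C/L$ in $L^2$, so $\lambda$ is an approximate eigenvalue. In both cases $\varrho\ge e^{\re\lambda}>1$.

Let $\tilde v$ be the difference of the nonlinear and linear solutions with data $v_0$. It solves the linearized equation with zero data and force $-\nabla\cdot(v\otimes v)$. Hence $\ddt\|\tilde v\|^2\le R\|\tilde v\|^2+C\|v\|_{L^4}^4$. By \eqref{RO},
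\[
\int_0^1\|v\|_{L^4}^4\,\ud t\le C\sup_{t\le1}\|v\|^2\int_0^1\|v\|_{H^1}^2\,\ud t\le C\|v_0\|^4 ,
\]
and Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Main Proofs}
The spectral radius formula gives $\|S^k\|\le C\varrho^{3k/2}$ for integers $k\ge0$. Suppose that $\|v(l)\|\le3\eta\varrho^l$ for all integers $0\le l<k$. Then Lemma~\ref{TIMEONE} gives
\begin{equation}\label{DUH}
\|v(k)-S^kv_0\|\le C\sum_{l=0}^{k-1}\varrho^{\frac32(k-1-l)}\eta^2\varrho^{2l}\le C_1(\eta\varrho^k)^2,
\end{equation}
where $C_1\ge1$ does not depend on $k$ or $\eta$. Set $\eta_0=(16C_1\varrho)^{-1}$. For $\eta<\eta_0$, let $T_\eta$ be the largest integer with $C_1\eta\varrho^{T_\eta}\le\frac14$. Then $T_\eta\le\ln(1/\eta)/\ln\varrho$.

A spectral point of $S$ of modulus $\varrho$ lies on the boundary of the spectrum, so it is an approximate eigenvalue. Hence there is a unit vector $\varphi$ with $\frac34\varrho^k\le\|S^k\varphi\|\le2\varrho^k$ for $0\le k\le T_\eta$. Since $S$ is real, one of $v_0=\eta\re\varphi$ and $v_0=\eta\im\varphi$ satisfies $\|S^{T_\eta}v_0\|\ge\frac12\eta\varrho^{T_\eta}$. For this $v_0$, \eqref{DUH} and induction show that $\|v(k)\|\le3\eta\varrho^k$ for all $k\le T_\eta$. Using \eqref{DUH} once more, we get $\|v(T_\eta)\|\ge\frac14\eta\varrho^{T_\eta}\ge\eta_0$. \qed

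\section{Conclusion}
The Meshalkin--Sinai value $\sqrt2$ is the exact threshold of global stability for the Kolmogorov flow on the strip, and for the family of all tori. The critical value itself belongs to the stable side, with a halved decay exponent. The proof rests on one explicit Lyapunov functional, whose form does not depend on the length of the domain.

Several questions are not answered here. On a fixed torus with $\alpha<1$, we do not cover the interval between $\sqrt2$ and $R_L(\alpha)$, whose length tends to zero with $\alpha$. On the strip, we prove decay of the energy only for localized data. Non-decaying and three-dimensional perturbations also remain to be studied.

\appendix
\section{Appendix}
We give here the two computations postponed above.

\subsection{Proof of Lemma~\ref{MODES}}\label{secA1}
Averaging the second component of \eqref{NS} in $y$ gives $V_t=V_{xx}-\rd_x\av{u_1u_2}$. By \eqref{PROD}, $\av{u_1u_2}=-\im(\bar aa_x)+\av{h_1h_2}$. Hence $V_t=j_x$.

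The vorticity is $\omega=V_x+\tilde\omega$, where $\tilde\omega=\operatorname{curl}\tilde u$. We have $\{\tilde\omega\}=-\varpi$ with $\varpi=a-a_{xx}$. The vorticity equation reads
\[
\omega_t+V\rd_y\tilde\omega+\tilde u_1V_{xx}+(\rd_x^2-\rd_y^2)(\tilde u_1\tilde u_2)+\rd_x\rd_y(\tilde u_2^2-\tilde u_1^2)=\Delta\omega-[r].
\]
Its first harmonic is
\[
\varpi_t=\varpi_{xx}-\varpi+r-i(V\varpi+V_{xx}a)+(1+\rd_x^2)n_1+i\rd_xn_2 .
\]
We apply $K$ and use the identities
\[
V\varpi+V_{xx}a=(1-\rd_x^2)(Va)+2(V_xa)_x,\qquad K(1+\rd_x^2)=1+2\rd_x^2K .
\]
This gives $a_t=f-z$. \qed

\subsection{Proof of Lemma~\ref{TRI}}\label{secA2}
Put $\delta=a-\beta$, so that $A-B=([-i\delta],[\delta_x])$. Only the second harmonic $h^{(2)}=([-2i\zeta]_2,[\zeta_x]_2)$ of $h$ contributes to $\mathcal T$. By \eqref{PROD} and \eqref{DB},
\[
\mathcal T=\frac1{\sqrt2}\re\int i\big(2\bar\zeta P+\bar\zeta_xQ\big)=\frac1{\sqrt2}\re\int i\bar\zeta\,(2P-Q_x),
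\]
where
\[
P=\beta a_x-\gamma a+\gamma_x\delta_x-\gamma\delta,\qquad Q=\gamma a_x-\gamma_xa+\gamma\delta_x-\beta\delta .
\]
Expanding, we find
\[
2P-Q_x=-2W-\gamma a_{xx}+\gamma_{xx}a+\big((\beta+\gamma_x)\delta_x-\gamma(\delta+\delta_{xx})\big).
\]
The last bracket is linear in $\delta$ and vanishes when $\delta$ is replaced by $\beta$. We may therefore replace $\delta$ by $a$ in it. Since $W_x=\gamma_xa-\beta a_{xx}$, the result is
\[
2P-Q_x=-3W+W_{xx}-2\gamma a_{xx}+(\beta a_{xx})_x .
\]
Integrating by parts, we obtain
\[
\sqrt2\,|\mathcal T|\le\|3\zeta-\zeta_{xx}\|\|W\|+\|2\gamma\bar\zeta+\beta\bar\zeta_x\|\|a_{xx}\| .
\]
By Plancherel's theorem, $\|3\zeta-\zeta_{xx}\|\le\|4\zeta-\zeta_{xx}\|=\|\nabla h^{(2)}\|\le\|\nabla h\|$. By \eqref{P1} and \eqref{POIN},
\[
\|2\gamma\bar\zeta+\beta\bar\zeta_x\|^2\le4\|\zeta\|^2+\|\zeta_x\|^2=\|h^{(2)}\|^2\le\tfrac14\|\nabla h\|^2 .
\]
These two bounds prove the lemma. \qed

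\end{document}
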